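\documentclass{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{section}{chapter}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fact}[1]{\par\smallskip\noindent(#1)\ }

\begin{document}
\frontmatter
\title{The Based Rings of Two-Sided Cells of\\ Affine Weyl Groups of Arbitrary Type}
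\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the based ring of every two-sided cell of an affine Weyl group: by a closed formula in types $B$, $C$, $D$, and in terms of Euler characteristics of Springer fibres in the other types.
\end{abstract}

\maketitle

\chapter*{Introduction}

Lusztig attached to each two-sided cell $\bc$ of an affine Weyl group a ring $J_\bc$ with a distinguished basis. Its structure constants are leading coefficients of those of the Kazhdan--Lusztig basis, and its simple modules give standard modules of the affine Hecke algebra. The cell corresponds to a nilpotent element $e$ in the Lie algebra of a complex group $G$. Let $F$ be the reductive centralizer of $e$. Lusztig conjectured in [L4] that $J_\bc$ is the ring $K_F(Y\times Y)$ of equivariant vector bundles on the square of a finite $F$-set $Y$.

Xi [X] proved this for $GL_n$ and $SL_n$. Bezrukavnikov and Ostrik [BO] proved that in every type $J_\bc=K_F(Y_e\times Y_e)$ for a \emph{centrally extended} set $Y_e$, whose points carry central extensions of their stabilizers. Nontrivial extensions do occur, already for $Sp_6$ [BDD, QX]. Thus to know $J_\bc$ is to know the stabilizers, the extensions and the multiplicities of the orbits in $Y_e$, and [BO] does not provide these. The closest earlier work is that of Hoang [Ho], who determines $Y_e$ in classical types for Jordan types with at most four parts. The cell $F_4(a_3)$ was treated with a computer in [GRR], and the second lowest cell of type $\tilde B_n$ is studied in [P]. A geometric model of $J_\bc$ as a ring, without its basis, is given in [BKK]. A conjectural description of the set underlying $Y_e$ is proposed in [L5].

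In this paper we determine $Y_e$, and hence the based ring $J_\bc$, for every almost simple group $G$ and every $e$.

In types $B$, $C$, $D$ the orbits are indexed by pairs of noncrossing matchings. The stabilizer and the extension are read off from the pair, and the multiplicity is a coefficient of an explicit power series (Theorem \ref{classical} and Proposition \ref{adjoint}). In the other types we express $Y_e$ through Euler characteristics of Springer fibres of reductive subgroups of $G$ (Theorems \ref{cyclic} and \ref{exceptional}). For $E_8(b_6)$ the stabilizers differ from those predicted in [L5].

There are three further results. We find exactly the cells of $Sp_{2n}$ and $Spin_n$ for which Lusztig's conjecture holds compatibly with the representation ring of $F$ (Theorem \ref{criterion}). We disprove the conjecture on left cells made in [X, 8.3] (Theorem \ref{xi}). We also show that $J/[J,J]$ has no torsion (Theorem \ref{cocenter}); the cocenter with complex coefficients is studied in [BDD, BKK].

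We do not tabulate the Euler characteristics in exceptional types; they can be obtained from Green functions. Nor do we describe which bundle corresponds to a given element of the cell, as [X] does in type $A$.

The proof in classical types runs as follows. The rank modulo $2$ of the Euler form on twisted equivariant $K$-theory counts points of $Y_e$. This rank extends to an additive invariant of arbitrary varieties, so we can compute it by cutting the Springer fibre into pieces. The idea of such an extension comes from [BLL, BGLL], and the recovery of separable algebras from $K$-theory from [TV]. The cutting is the usual one, by the first line of a flag (see [K]). It produces two commuting Temperley--Lieb algebras, and the resulting recursion is solved by the link pattern polynomials of [DZ]. In exceptional types Euler characteristics suffice for all but twelve cells. For those we need the integral cocenter, which we use in the spirit of Geck and Rouquier [GR].

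Chapter 1 recalls the set $Y_e$ and settles cyclic component groups. Chapter 2 constructs the invariant, and Chapter 3 contains the combinatorics. Chapter 4 treats types $B$, $C$, $D$. Chapter 5 treats the cocenter and the twelve remaining cells.

\mainmatter

\chapter{Cells and Centrally Extended Sets}

Sections 1.1--1.3 fix notation and state the known results on which we build. In section 1.4 we determine $Y_e$ when the component group is cyclic.

\section{Based ring}

Let $G$ be an almost simple complex group with Weyl group $W_0$, and let $W$ be the semidirect product of $W_0$ with the character lattice of a maximal torus. We use the notation of [X, Chapter 1]. Thus the Hecke algebra $\cH$ over $\Z[q,q^{-1}]$ has bases $\tilde T_w$ and $C_w$, and $J=\bigoplus J_\bc$ has basis $t_w$. Let $\phi:\cH\to J[q,q^{-1}]$ be Lusztig's homomorphism. The following facts come from [L2, \S2].

\fact{a} The map $\phi$ extends to a topological isomorphism $\hat\cH\to\hat J$. These completions consist of the infinite sums of basis elements whose coefficients lie in $\Z((q^{-1}))$ and tend to $0$.

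\fact{b} If $w\in\bc$ and $E$ is a finite-dimensional complex $J_\bc$-module, then $\tr(C_w,\phi^*E)=q^{a(\bc)}\tr(t_w,E)+{}$terms of lower degree.

\section{Centrally extended sets}

For a reductive group $H$, let $H^2(H)$ be the finite group of central extensions of $H$ by $\C^*$, written additively. If $a,b\in H$ commute, $\alpha(a,b)\in\C^*$ denotes the commutator of their lifts to the extension $\alpha$.

A \emph{centrally extended $F$-set} $Y$ is the set of simple modules of a finite-dimensional semisimple algebra on which $F$ acts, the algebra being taken up to equivariant Morita equivalence. The stabilizer $F_y$ contains $F^\circ$. It acts projectively on the module $y$, with a class $\alpha_y\in H^2(F_y)$. We write $[F_y,\alpha_y]$ for the orbit of $y$.

Let $K_F(Y\times Y')$ be the Grothendieck group of equivariant bimodules. It has a basis indexed by the $F$-orbits of triples $(y,y',\rho)$, where $\rho$ is an irreducible projective representation of $F_y\cap F_{y'}$ of class $\alpha_y-\alpha_{y'}$. The based ring $K_F(Y\times Y)$ depends only on the list of orbits of $Y$. Put
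\[N(H,\alpha)=\#\{y\in Y^H:\ \alpha_y|_H=\alpha\}.\]
Descending induction on $H$ gives the following.

\fact{a} The numbers $N(H,\alpha)$, for $F^\circ\subset H\subset F$, determine $Y$.

\section{The set $Y_e$}

Let $e$ correspond to the cell $\bc$ under the bijection of [L4]. Let $F$ be the centralizer in $G$ of an $\mathfrak{sl}_2$-triple containing $e$. Let $\cB_e$ be the Springer fibre, $S$ the Slodowy slice at $e$, and $\tilde S$ the preimage of $S$ in the Springer resolution. The group $F\times\C^*$ acts on $\tilde S$, and $\C^*$ contracts $S$ to $e$.

Let $\mathcal E$ be the tilting bundle of [BM], and put $\cA=\End(\mathcal E|_{\tilde S})^{\rm op}$. After a Morita equivalence we may assume that $\mathcal E$ is equivariant for the adjoint group. Define $Y_e$ to be the set of simple modules of the fibre of $\cA$ at $e$. It is a centrally extended $F$-set, pulled back from the one for the adjoint group.

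\fact{a} [BM] The graded algebra $\cA$ is finite over $\C[S]$ and has finite global dimension. There is an equivalence $D^b(\operatorname{Coh}\tilde S)\simeq D^b(\cA\text{-mod})$, also equivariantly for any reductive group mapping to $F\times\C^*$. Sheaves supported on $\cB_e$ correspond to modules supported at $e$. The summand $\mathcal O$ of $\mathcal E$ gives an orbit $[F,0]$ in $Y_e$.

\fact{b} [BO; B; BL, \S8] (see also [BKK, 2.5]) There is an isomorphism of based rings $J_\bc\simeq K_F(Y_e\times Y_e)$. Left cells correspond to orbits. The element $t_d$ of a distinguished involution $d$ is the unit of its orbit $O_d$. The centre of $G$ acts on the bundle $t_w$ by the class of $w$ modulo the root lattice.

\fact{c} The ring $J_\bc$ acts on $\C[Y_e]$ by the ranks of bundles. Pulled back by $\phi$ at $q=1$, this is the Springer representation $K(\cB_e)\otimes\C=H_*(\cB_e)$ of $W_0$, compatibly with $F$. We normalize it so that the regular element gives the representation of the cell $\{1\}$.

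\smallskip
Statement (c) is part of the same construction. Indeed $\cH$ acts on both $J_\bc[q,q^{-1}]$ and $K(\cB_e)$ by convolution with $\cA$-bimodules, and the first action is the one through $\phi$; see [BKK, 2.3, 2.5].

\section{Commuting pairs}

We write $\chi$ for the Euler characteristic. Numbers $\chi(\cB_e^{a,b})$ are used for a similar purpose in [Ho] and [L5].

\begin{prop}\label{pairs}
For commuting semisimple elements $a,b\in F$ we have
\[\sum_{y\in Y_e^{a,b}}\alpha_y(a,b)=\chi(\cB_e^{a,b}).\tag{$*$}\]
\end{prop}

\begin{proof}
Let $C$ be the Zariski closure of the group generated by $a$. By the localization theorem, the fibre of $K_C(\cB_e)\otimes\C$ at $a$ is $K(\cB_e^a)\otimes\C$. The variety $\cB_e^a$ is a disjoint union of Springer fibres of $Z_G(a)^\circ$. By [DLP] the fibre is therefore $H_*(\cB_e^a)$, which has no odd part. So $b$ has trace $\chi(\cB_e^{a,b})$ on it.

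By 1.3(a) the same fibre is a sum of lines indexed by $Y_e^a$. The element $b$ permutes these lines. If it fixes $y$, it twists the $C$-equivariant structure on $y$ by the commutator character. Comparing traces gives $(*)$ up to interchanging $a$ and $b$, and the right side is symmetric.
\end{proof}

The right side of $(*)$ vanishes if $a,b$ lie in no common torus. Otherwise it is $|W_0|/|W_M|$ times the Euler characteristic of the Springer fibre of $e$ in $M=Z_G(a,b)^\circ$.

\begin{thm}\label{cyclic}
Let $F^\circ\subset H\subset F$ with $H/F^\circ$ cyclic. For every character $\zeta$ of $H^2(H)$ there are commuting semisimple elements $a_\zeta,b_\zeta$ which generate $H$ modulo $F^\circ$ and satisfy $\alpha(a_\zeta,b_\zeta)=\zeta(\alpha)$ for all $\alpha$. Any centrally extended set satisfying $(*)$ has
\[N(H,\alpha)=\frac1{|H^2(H)|}\sum_\zeta\zeta(\alpha)^{-1}\chi(\cB_e^{a_\zeta,b_\zeta}).\]
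In particular $(*)$ determines $Y_e$ if $F/F^\circ$ is cyclic.
\end{thm}

\begin{proof}
Choose a central extension of $H$ by a torus from which every class in $H^2(H)$ is obtained by a character of the torus. Let $K$ be a maximal compact subgroup of the extension, and $T$ its intersection with the torus. A character of $T$ gives the zero class exactly when it extends to $K$. Hence $H^2(H)$ is dual to $T\cap[K,K]$. Let $\sigma$ generate $K/K^\circ$. It suffices to write each $z\in T\cap[K,K]$ as $[a,b]$ with $a\in\sigma K^\circ$ and $b\in K^\circ$.

Let $K'$ be the derived group of $K^\circ$ and $Z$ the connected centre of $K^\circ$. Then $[K,K]=K'\cdot\{[\sigma,t]:t\in Z\}$. So $z=z_1[\sigma,t]$ with $z_1$ central in $K'$. In the simply connected cover of $K'$, the conjugacy classes twisted by $\sigma^{-1}$ form a compact convex polytope. Multiplication by a lift of $z_1$ fixes one of them, by Brouwer's theorem. Thus $z_1=[a,b_1]$ with $a\in\sigma K'$ and $b_1\in K'$, and $z=[a,b_1t]$.

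The formula now follows from $(*)$ by Fourier inversion, and the last assertion from 1.2(a).
\end{proof}

For adjoint groups this covers type $A$ and all but twelve exceptional orbits. For instance, let $G=PGL_n$, and let $d$ be the greatest common divisor of the multiplicities of the Jordan blocks of $e$. Then $F$ is connected and $H^2(F)=\Z/d$. For $\zeta\ne1$ the lifts of $a_\zeta,b_\zeta$ to $GL_n$ do not commute, so they fix no flag. Hence each of the $d$ classes occurs on $\chi(\cB_e)/d$ points of $Y_e$.

\chapter{An Additive Invariant of Varieties}

In this chapter $\Pi$ is an elementary abelian $2$-group, written additively. We identify $H^2(\Pi)$ with the alternating $\bF_2$-valued forms on $\Pi$. Varieties are quasi-projective. We define the invariant in section 2.1, compute with it in section 2.2, and compare it with $Y_e$ in section 2.3.

\section{The definition}

A \emph{test} is a triple $t=(\eta,N,\alpha)$. Here $\eta:H\to\Pi$ is a homomorphism from an elementary abelian $2$-group, $N$ is a subgroup of $H$, and $\alpha\in H^2(H)$. Let $\mathsf F(\Pi)$ be the group of integer-valued functions on tests.

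Let $X$ be a smooth projective $\Pi$-variety. On the Grothendieck group of $\alpha$-twisted $H$-equivariant coherent sheaves on $X$, consider the form
\[\chi_t(E,E')=\sum_i(-1)^i\dim\Ext^i_X(E,E')^N.\]
It has finite rank by Riemann--Roch. Let $\cl X(t)$ be the rank of its reduction modulo $2$. For a centrally extended $\Pi$-set $Y$, define $\cl Y$ in the same way, using modules over the semisimple algebra.

\begin{lem}\label{count}
If $H\subset\Pi$ and $t=(H\hookrightarrow\Pi,0,\alpha)$, then $\cl Y(t)=N(H,\alpha)$.
\end{lem}

\begin{proof}
Distinct $H$-orbits are orthogonal. The simple objects supported on the orbit of $y$ correspond to the irreducible projective representations $\rho$ of $H_y$ of class $\alpha-\alpha_y$. The form on them is $[H:H_y]\dim\rho\dim\rho'$. This is even unless $H_y=H$ and $\alpha_y|_H=\alpha$. In that case it is $1$ for all $\rho,\rho'$.
\end{proof}

By 1.2(a), the free abelian group $\mathsf B(\Pi)$ on the orbits $[H,\alpha]$ therefore embeds in $\mathsf F(\Pi)$.

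\begin{lem}\label{additive}
The function $\cl X$ extends uniquely to all $\Pi$-varieties so that $\cl X=\cl Z+\cl{X\setminus Z}$ for every closed invariant $Z\subset X$.
\end{lem}

\begin{proof}
We first show that the rank is additive for a semiorthogonal decomposition $\langle\mathcal C,\mathcal C'\rangle$ with equivariant admissible terms. The Grothendieck group is $K\oplus K'$, and $\chi_t(K',K)=0$. The left adjoint of the inclusion of $\mathcal C'$ gives $\lambda:K\to K'$ with $\chi_t(k-\lambda k,K')=0$. Replace $k$ by $k-\lambda k$ in the first variable. The form becomes block diagonal, and its diagonal blocks do not change. So the ranks add.

Orlov's decompositions for projective bundles and blow-ups [O] hold equivariantly [E]. If $\tilde X$ is the blow-up of a smooth invariant $Z\subset X$, with exceptional divisor $\tilde Z$, they give $\cl{\tilde X}-\cl{\tilde Z}=\cl X-\cl Z$. By Bittner's theorem [Bi, \S7], the Grothendieck group of $\Pi$-varieties is presented by the smooth projective ones and these relations.
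\end{proof}

\section{Some operations}

We need four operations on functions of tests.

\fact{a} For $\psi:\Pi'\to\Pi$, put $(\psi^*f)(\eta,N,\alpha)=f(\psi\eta,N,\alpha)$.

\fact{b} For $\beta\in H^2(\Pi)$, put $(\beta f)(\eta,N,\alpha)=f(\eta,N,\alpha+\eta^*\beta)$.

\fact{c} For $f\in\mathsf F(\Pi\times\mu_2)$, put $(\Av f)(\eta,N,\alpha)=f(\eta\times{\rm id},N\times\mu_2,\alpha)$, with $\alpha$ pulled back to $H\times\mu_2$.

\fact{d} Let $\Pi'\subset\Pi$ have index two, let $f\in\mathsf F(\Pi')$, and put $H'=\eta^{-1}\Pi'$. Define $(\Ind f)(t)$ to be $2f(t)$ if $H'=H$, to be $f(\eta|_{H'},N\cap H',\alpha|_{H'})$ if $N\not\subset H'$, and to be $0$ otherwise.

\smallskip
On centrally extended sets these are, in order, pullback, twisting by $\beta$, the crossed product with $\mu_2$, and induction. On varieties (a) is pullback, and (d) sends $\cl Z$ to $\cl{\Pi\times^{\Pi'}Z}$. Only (d) needs a word. If $H'\neq H$, the Ext groups are induced from $H'$. Their $N$-invariants are then the $(N\cap H')$-invariants when $N\not\subset H'$, and have even dimension otherwise.

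\begin{lem}\label{rules}
{\rm(a)} If $X$ is a $\Pi\times\C^*$-variety, then $\cl X=\cl{X^{\C^*}}$.

{\rm(b)} If $X$ is a $\Pi\times\mu_2$-variety, then $\Av\cl X=\cl{X/\mu_2}+\cl{X^{\mu_2}}$.
\end{lem}

\begin{proof}
(a) For an equivariant line bundle $\mathcal L$ on a variety $Z$ we have $\cl{\bP(\mathcal L\oplus\mathcal O)}=2\cl Z$. For smooth projective $Z$ this is Orlov's formula. The general case follows by induction on the dimension, since an equivariant line bundle on a smooth variety extends to a smooth equivariant compactification. So the complement of the zero section of $\mathcal L$ has class $0$. Now $X\setminus X^{\C^*}$ is stratified by invariant pieces which are torsors under quotients of $\C^*$. Each piece is such a complement.

(b) Both sides are additive. By equivariant resolution, blowing up the fixed locus, and induction on the dimension, we may assume that $X$ is smooth and projective, and that $X^{\mu_2}$ is either $X$ or a smooth divisor (possibly empty). In the first case the equivariant category is two copies of $D^b(X)$. In the second case $X/\mu_2$ is smooth. The $\mu_2$-equivariant derived category then has a semiorthogonal decomposition into $D^b(X/\mu_2)$ and $D^b(X^{\mu_2})$ [CP, \S4], by functors commuting with $\Pi$. So the ranks add.
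\end{proof}

Let $\hat\Pi=\Hom(\Pi,\bF_2)$, and give $\Pi\oplus\hat\Pi$ the quadratic form $(g,\xi)\mapsto\xi(g)$. The orbits $[H,\alpha]$ correspond bijectively to the maximal totally singular subspaces, which we call \emph{Lagrangians}, by
\[L=\{(h,\xi):\ h\in H,\ \xi|_H=\alpha(h,\cdot)\}.\]
For a singular vector $u\neq0$, define an operator $\mathsf m_u$ on $\mathsf B(\Pi)$ by
\[\mathsf m_uL=2L\ \text{ if }u\in L,\qquad \mathsf m_uL=(L\cap u^\perp)+\bF_2u\ \text{ otherwise.}\]
If $u,u'$ span a totally singular plane $P$, then $\mathsf m_u\mathsf m_{u'}L$ is $2^{\dim(L\cap P)}$ copies of $(L\cap P^\perp)+P$. In particular this operator depends only on $P$. It is also clear that $\mathsf m_{(0,\ve)}$ is restriction to $\ker\ve$ followed by induction.

\begin{prop}\label{torus}
Let $g\in\Pi$ and $\ve\in\hat\Pi$ be nonzero, with $\ve(g)=0$. Let $Z$ be a $\Pi$-variety with $\cl Z\in\mathsf B(\Pi)$. Let $\Pi$ act on $\C^*$ by inversion through $\ve$, and let $\mu_2$ act on $\C^*\times Z$ by $(t,z)\mapsto(-t,gz)$. Put $u=(g,0)$ and $u'=(g,\ve)$. Then
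\[\cl{(\C^*\times Z)/\mu_2}=(\mathsf m_u+\mathsf m_{u'}-\mathsf m_u\mathsf m_{u'})\cl Z.\]
\end{prop}

\begin{proof}
Write elements of $\Pi\times\mu_2$ as $(\gamma,x)$ with $x\in\bF_2$. Put $\psi(\gamma,x)=\gamma+xg$, and let $\beta$ be the form $\ve(\gamma)x'+\ve(\gamma')x$. We first check that $\Av\beta\psi^*=\mathsf m_{u'}$ on an orbit $[H,\alpha]$.

If $g\notin H$, then $\mu_2$ acts freely. We get the orbit with stabilizer $H+\bF_2g$, whose form extends $\alpha$ and pairs $g$ with $H$ by $\ve$. If $g\in H$, then $\mu_2$ fixes each simple module. The group $H$ permutes the two equivariant structures on it through the character $\alpha(g,\cdot)+\ve$. We get two copies of $[H,\alpha]$ if this character is zero, which means that $u'\in L$. Otherwise we get its kernel, with the restriction of $\alpha$. In each case the result is $\mathsf m_{u'}L$. The same argument with $\ve=0$ gives $\Av\psi^*=\mathsf m_u$.

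The action of $\Pi\times\mu_2$ on $\bP^1\supset\C^*$ comes from a projective representation of class $\beta$. The decomposition $\langle\mathcal O,\mathcal O(1)\rangle$ gives $\cl{\bP^1\times Z}=(1+\beta)\psi^*\cl Z$. This holds for smooth projective $Z$, hence for all $Z$. Also $\cl{\{0,\infty\}\times Z}=\psi^*\mathsf m_{(0,\ve)}\cl Z$. Subtract, and apply Lemma \ref{rules}(b) to the free action on $\C^*\times Z$. Finally $\mathsf m_u\mathsf m_{(0,\ve)}=\mathsf m_u\mathsf m_{u'}$.
\end{proof}

\section{The invariant of $\cB_e$}

\begin{prop}\label{compare}
Let $H\subset\Pi\subset F$ and $t=(H\hookrightarrow\Pi,0,\alpha)$. Then $\cl{\cB_e}(t)$ is the number $N(H,\alpha)$ for $Y_e$.
\end{prop}

\begin{proof}
Consider $\alpha$-twisted $H\times\C^*$-equivariant sheaves on $\tilde S$ supported on $\cB_e$. Their graded Euler form $\chi_v$, without taking $H$-invariants, has values in $\Z[v,v^{-1}]$. We compute the rank $r$ over $\bF_2(v)$ of its reduction modulo $2$ in two ways.

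The variety $X=\cB_e^{\C^*}=\tilde S^{\C^*}$ is smooth and projective. Every invariant subvariety of $\cB_e\setminus X$ has a dense invariant open set carrying an invertible $H$-invariant function of nonzero weight. So each class on $\cB_e\setminus X$ is killed by a product of factors $1-v^k$ with $k\ne0$. Hence $r$ is the rank on the classes pushed forward by $i:X\to\tilde S$. If $\mathcal N$ is the normal bundle of $X$, then
\[\chi_v(i_*E,i_*E')=\chi_v\Big(E,\ E'\otimes\sum_j(-1)^j\Lambda^j\mathcal N\Big).\]
The last factor is invertible over $\Z((v))$, because the weights of $\mathcal N$ are nonzero. Therefore $r=\cl X(t)$, which is $\cl{\cB_e}(t)$ by Lemma \ref{rules}(a).

Now use 1.3(a). Grade each simple $\cA$-module at $e$ so that its lowest degree is $0$. Let $L_i$ be the resulting simple twisted equivariant modules, and $P_i$ their projective covers. Finite projective resolutions give $[L_i]=\sum_j c_{ij}(v)[P_j]$. The matrix $(c_{ij})$ is invertible over Laurent series, its inverse being the graded Cartan matrix. Moreover $\chi_v(P_j,L_k)=\dim\Hom_{\cA}(L_j,L_k)$. So $r=\cl{Y_e}(t)$, and Lemma \ref{count} applies.
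\end{proof}

\chapter{Noncrossing Matchings}

Fix a type $B$, $C$ or $D$ and an integer $m\ge0$, odd in type $B$ and even in type $D$. Put $\delta=1$ in type $C$ and $\delta=0$ otherwise. In section 3.1 we attach an orbit to a pair of matchings. In section 3.2 we define the power series which will give its multiplicity.

\section{The orbit of a pair of matchings}

A \emph{pair} $(M,M')$ consists of two noncrossing perfect matchings. In type $D$ both are on the nodes $1,\dots,m$. In types $B$ and $C$, the matching $M$ is on $1,\dots,2\lceil m/2\rceil$ and $M'$ is on $0,\dots,2\lfloor m/2\rfloor+1$.

The Temperley--Lieb operator $e_j$ doubles a matching which contains the arc $\{j,j+1\}$. Otherwise it replaces the arcs $\{j,k\},\{j+1,l\}$ by $\{j,j+1\},\{k,l\}$. On the span of the pairs, let $A_j$ be $e_j$ acting on $M$, and let $B_j$ be $e_j$ acting on $M'$. Put
\[T_j=-(1-A_j)(1-B_j).\]
Let $\cup_j$ insert two new nodes $j,j+1$, joined by an arc. On a pair it does so in both matchings.

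Let $D=\bF_2^m$, with basis $g_j$ and dual basis $\ve_j$, and put $g_0=g_{m+1}=0$. For adjacent nodes $j,j+1$ put
\[u_j=(g_j+g_{j+1},0),\qquad u'_j=(g_j+g_{j+1},\ \ve_j+\ve_{j+1}),\]
the second only for $1\le j<m$. For $M$ define $p_j=u_j$ if $j$ is odd, and $p_j=u_j'$ if $j$ is even. For $M'$ define $p'_j=u'_j$ if $j$ is odd, and $p_j'=u_j$ if $j$ is even. An arc $\{i<j\}$ of $M$ gets the vector $p_i+\dots+p_{j-1}$, and an arc of $M'$ gets $p'_i+\dots+p'_{j-1}$. Let $L(M,M')$ be the span of the vectors of all arcs.

\begin{lem}\label{TL}
{\rm(a)} $L(M,M')$ is a Lagrangian, and it determines $(M,M')$.

{\rm(b)} On these Lagrangians $\mathsf m_{p_j}$ acts as $A_j$, and $\mathsf m_{p'_j}$ acts as $B_j$.

{\rm(c)} $\cup_j$ corresponds to pullback along the map $D\to\bF_2^{m-2}$ forgetting the coordinates $j,j+1$, followed by $\mathsf m_{(0,\ve_j+\ve_{j+1})}$.

{\rm(d)} In type $C$, pullback along the map $D\to\bF_2^{m-1}$ forgetting the last coordinate corresponds to adding the arc $\{m,m+1\}$ to the matching which acquires the node $m+1$.
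\end{lem}

\begin{proof}
All $p_j$ and $p_j'$ are singular. Every $p_j$ is orthogonal to every $p'_k$. The vectors $p_j,p_k$ pair nontrivially exactly when $|j-k|=1$, and the same holds for $p_j',p_k'$. Thus $p_j$ pairs nontrivially with an arc of $M$ exactly when that arc contains one of $j,j+1$ and not the other. This gives (b) whenever $L(M,M')$ is a Lagrangian. For the pair all of whose arcs join adjacent nodes, it visibly is one. Every pair is reached from this one by the operators $A_j$ and $B_j$. So (b) and the first part of (a) follow.

In type $D$ the vectors $p_j,p_j'$ are linearly independent. In types $B$ and $C$ their only relation is $\sum_{j\rm\ odd}p_j=\sum_{j\rm\ even}p'_j$. Its two sides are the sums of all arcs of $M$ and of $M'$. So $L(M,M')$ meets the span of the $p_j$ in the span of the arcs of $M$, which determines $M$. The same argument applies to $M'$.

The operation in (c) adjoins $u_j$ and $u_j'$ to a Lagrangian. Inserting the two nodes changes the vectors of the old arcs only by multiples of $u_j+u_j'$. In (d) the operation adjoins $(g_m,0)$, and the old arcs change only by multiples of this vector.
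\end{proof}

We write $[H(M,M'),\alpha(M,M')]$ for the corresponding orbit. The group $H(M,M')$ is spanned by the elements $g_i+g_j$ for the arcs $\{i,j\}$. It consists of the $g\in D$ whose coordinates have sum zero on each closed loop of $M\cup M'$. If an arc has vector $(g,\xi)$, then $\alpha(M,M')(g,\cdot)$ is the restriction of $\xi$. From now on we identify pairs with elements of $\mathsf B(D)$.

\section{A power series}

For a noncrossing matching $M$ of $1,\dots,2k$, put $f_M=\prod(z_i-z_j)$, the product over its arcs with $i$ odd and $j$ even. By Rumer's classical theorem, the $f_M$ form a basis of the translation invariant forms of degree $k$ which have degree at most one in each variable. If $s_j$ interchanges the indices $j$ and $j+1$, the Pl\"ucker relation gives $(1-s_j)f_M=f_{e_jM}$. Define polynomials $P_M(x_1,\dots,x_{2k})$ by
\[\det\big(z_ix_i^{k-1},\ x_i^{k-1},\ \dots,\ z_ix_i,\ x_i,\ z_i,\ 1\big)_{1\le i\le2k}=\sum_MP_M(x)f_M(z),\]
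and put $P=\sum_M P_M\,M$. Each $P_M$ is homogeneous of degree $k(k-1)$, and has degree at most $k-1$ in each variable. These are the polynomials of [DZ] in the classical limit. We need two properties.

\fact{a} $P(s_jx)=(e_j-1)P(x)$.

\fact{b} At $x_j=x_{j+1}=t$ we have $P=\prod_{i<j}(x_i-t)\prod_{i>j+1}(t-x_i)\cdot\cup_jP(\hat x)$. Here the hat omits the indices $j,j+1$.

\smallskip
Property (a) is the antisymmetry of the determinant. For (b), replace the powers of $x_i$ by powers of $x_i-t$. The determinant becomes $(z_j-z_{j+1})\prod_{i\ne j,j+1}(x_i-t)$ times the smaller determinant. It remains to note that $f_{\cup_jM}=(-1)^{j-1}(z_j-z_{j+1})f_M$.

Apply this construction to the nodes of $M$ and to those of $M'$, taken in their order, and then remove the extra variables as follows. For the node $0$ take the coefficient of $x_0^{k-1}$. For the node $m+1$ put $x_{m+1}=0$ in type $C$, and take the coefficient of $(-x_{m+1})^{k-1}$ in type $B$. Define
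\[\Psi(x_1,\dots,x_m)=\frac{\sum_{(M,M')} P_M\,P_{M'}\cdot(M,M')}{\prod_{1\le i<j\le m}(x_i-x_j)}.\]
It is homogeneous of degree $-(1-\delta)\lfloor m/2\rfloor$. Expand it by $(x_i-x_j)^{-1}=\sum_{k\ge0}x_j^kx_i^{-k-1}$ for $i<j$. For $a\in\Z^m$ define
\[E(a)=\text{the coefficient of }x_1^{a_1}\cdots x_m^{a_m}\text{ in }\exp(x_1+\dots+x_m)\,\Psi(x).\]
This is a finite sum. Put $n(a)=\sum a_j+(1-\delta)\lfloor m/2\rfloor$, and let $\one_j$ be the $j$th unit vector.

\begin{prop}\label{recursion}
{\rm(a)} $n(a)E(a)=\sum_jE(a-\one_j)$.

{\rm(b)} $E(s_ja)=T_jE(a)+\frac{2^l}{l!}\cup_jE(\hat a)$, where $l=a_j+a_{j+1}+1-\delta$. The last term is absent if $l<0$.

{\rm(c)} $E(a)=0$ if $a_m<0$. In type $C$, $E(a_1,\dots,a_{m-1},0)$ is the pullback of $E(a_1,\dots,a_{m-1})$.

{\rm(d)} If $a_j=a_{j+1}$, every pair occurring in $E(a)$ has the arc $\{j,j+1\}$ in $M$ or in $M'$.
\end{prop}

\begin{proof}
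Only the term of degree $n(a)$ of the exponential contributes to $E(a)$. This gives (a).

By 3.2(a), $\Psi(s_jx)=T_j\Psi(x)$ as rational functions. By 3.2(b), the value of $(x_j-x_{j+1})\Psi$ at $x_j=x_{j+1}=t$ is $t^\delta\cup_j\Psi(\hat x)$. The two expansions of $(x_j-x_{j+1})^{-1}$ differ by $\Delta=\sum_{k\in\Z}x_{j+1}^kx_j^{-k-1}$. Also $T_j\cup_j=-\cup_j$. Hence the expanded series satisfy
\[s_j\Psi=T_j\Psi+\Delta\,x_j^\delta\cup_j\Psi(\hat x).\]
Multiply by the exponential and take coefficients. The coefficient of $x_j^{a_j}x_{j+1}^{a_{j+1}}$ in $\Delta\, x_j^\delta\exp(x_j+x_{j+1})$ is that of $t^l$ in $\exp(2t)$. This proves (b).

The expansion has no negative powers of $x_m$. In type $C$, apply 3.2(b) with $x_m=x_{m+1}=0$ to the matching containing the node $m+1$. The resulting factor $x_1\cdots x_{m-1}$ cancels against the denominator. With Lemma \ref{TL}(d) this gives (c).

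Finally, let $a_j=a_{j+1}$. By (b), the coefficient of a pair with no arc $\{j,j+1\}$ equals its own negative. This proves (d).
\end{proof}

\chapter{The Based Rings for Types $B$, $C$, $D$}

Let $V$ be a symplectic space (type $C$) or an orthogonal space (types $B$, $D$), and put $n=\lfloor\dim V/2\rfloor$. We write the Jordan type of $e$ as follows. The even parts in type $C$, and the odd parts in types $B$ and $D$, are called \emph{rows}. They are
\[2a_1+1-\delta\ \ge\ \dots\ \ge\ 2a_m+1-\delta.\]
The other parts come in equal pairs $\nu_1,\nu_1,\dots,\nu_k,\nu_k$.

The multiplicity space $U_i$ of the rows of size $i$ is orthogonal. The reductive centralizer of $e$ in the isometry group is $\prod O(U_i)$ times a product of symplectic groups. We let $D$ be the diagonal subgroup of $\prod O(U_i)$, so that $g_j$ acts by $-1$ on the $j$th row.

We compute the invariant in section 4.1 and deduce the main theorem in section 4.2. Sections 4.3 and 4.4 contain the applications.

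\section{Isotropic flags}

Let $\cF(V)$ be the variety of $e$-stable isotropic flags $V_1\subset\dots\subset V_n$. It is $\cB_e$ in types $B$ and $C$. In type $D$, for $V\ne0$, it is the union of two Springer fibres.

\begin{lem}\label{strip}
Let $V$ be the orthogonal sum of $V'$ and $U\oplus U^*$, where $U,U^*$ are isotropic Jordan blocks of size $\nu$. Let $\Pi$ act by isometries commuting with $e$, and by scalars on $U\oplus U^*$. Then $\cl{\cF(V)}=2^\nu\binom n\nu\cl{\cF(V')}$.
\end{lem}

\begin{proof}
Let $\C^*$ act with weights $0,1,-1$ on $V',U,U^*$. A fixed flag is a shuffle of a flag in $\cF(V')$ with a graded flag in $U\oplus U^*$. There are $2^\nu$ of the latter, since at each step one enlarges either the part in $U$ or the part in $U^*$. Apply Lemma \ref{rules}(a).
\end{proof}

\begin{prop}\label{flags}
In $\mathsf F(D)$ we have $\displaystyle\cl{\cF(V)}=n!\prod_{s=1}^k\frac{2^{\nu_s}}{\nu_s!}\cdot E(a)$. In particular this class lies in $\mathsf B(D)$.
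\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. By Lemma \ref{strip} we may assume $k=0$, so that $n=n(a)$. Let $v_j$ span the kernel of $e$ in the $j$th row. Let $p,\dots,q$ be the rows of one size $i$. For $p\le j\le q$, let $Z_j$ consist of the flags whose line $V_1$ is spanned by a vector in $v_j+\C v_{j+1}+\dots+\C v_q$.

The torus of the $\mathfrak{sl}_2$-triple commutes with $D$ and preserves each $Z_j$. All its fixed points lie in $Z_1\sqcup\dots\sqcup Z_m$. So $\cl{\cF(V)}=\sum_j\cl{Z_j}$ by Lemma \ref{rules}(a). By Proposition \ref{recursion}(a), it suffices to prove that
\[\cl{Z_j}=(n-1)!\,E(a-\one_j),\]
and that this lies in $\mathsf B(D)$. We do so by descending induction on $j$ from $q$ to $p$.

Let $j=q$. If $i=1$, then $v_q$ is not isotropic, and both sides vanish. Otherwise $Z_q=\cF(v_q^\perp/v_q)$, and the Jordan type is obtained by shortening the $q$th row by two. The claim follows by induction on $n$. When the row disappears we use Proposition \ref{recursion}(c).

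Let $j<q$. Projecting $V_1$ to the span of $v_j,v_{j+1}$ gives a map $Z_j\sqcup Z_{j+1}\to\bP^1$. It is equivariant for the group $O_2$ acting on the rows $j,j+1$. Its fibre over $\C v_{j+1}$ is $Z_{j+1}$.

The group $SO_2$ is transitive on the anisotropic lines of the multiplicity plane, with stabilizer generated by $g_j+g_{j+1}$. The part over these lines is therefore $(SO_2\times Z_{j+1})/\mu_2$. By Proposition \ref{torus} and Lemma \ref{TL}(b), its class is
\[(A_j+B_j-A_jB_j)\cl{Z_{j+1}}=(1+T_j)\cl{Z_{j+1}}.\]

The two isotropic lines are interchanged through the character $\ve_j+\ve_{j+1}$. Let $\ell$ be one of them. Its stabilizer $D'$ in $D$ commutes with $SO_2$. In the fibre over $\ell$, the flags fixed by $SO_2$ have $V_1=\ell$. So this fibre has the same class over $D'$ as $\cF(\ell^\perp/\ell)$. In $\ell^\perp/\ell$ the two rows are replaced by dual isotropic blocks of size $l=i-1$, on which $D'$ acts by scalars. By Lemma \ref{strip}, induction on $n$ and Lemma \ref{TL}(c), the part over the two isotropic lines has class $(n-1)!\,\frac{2^l}{l!}\cup_jE(\hat a)$.

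Adding the two parts and subtracting $\cl{Z_{j+1}}$, we get
\[\cl{Z_j}=(n-1)!\Big(T_jE(a-\one_{j+1})+\frac{2^l}{l!}\cup_jE(\hat a)\Big).\]
This is $(n-1)!\,E(a-\one_j)$ by Proposition \ref{recursion}(b). Each step preserves $\mathsf B(D)$.
\end{proof}

\section{The based ring $J_\bc$}

Let $G=Sp(V)$ or $SO(V)$, and put $D_G=D\cap G$. Then $F=F^\circ D_G$. The next lemma is proved for $Sp(V)$ in [Ho, \S2].

\begin{lem}\label{restrict}
For $F^\circ\subset H\subset F$, restriction $H^2(H)\to H^2(H\cap D)$ is injective.
\end{lem}

\begin{proof}
Let $\tilde H$ be an extension in which the preimage of $H\cap D$ is abelian. For $r\ge3$ the spin cover of $SO_r$ is nonabelian over the diagonal subgroup. So there is a splitting $s$ over $F^\circ$.

Conjugation by $H\cap D$ changes $s$ by a $1$-cocycle with values in the characters of the factors $SO_2$. On one such factor the cocycle vanishes on the elements centralizing that factor, and takes a single value $t\mapsto t^c$ on the others. Evaluating at $-1\in D$ shows that $c$ is even. So the cocycle is a coboundary, and we may take $s(F^\circ)$ to be normal. The group $\tilde H/s(F^\circ)$ is then an abelian extension of a finite group by $\C^*$, and hence splits.
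\end{proof}

\begin{thm}\label{classical}
Let $G=Sp(V)$ or $SO(V)$, and assume $m>0$ in type $D$. Then $J_\bc\simeq K_F(Y_e\times Y_e)$ as based rings, where $Y_e$ is as follows. For each pair $(M,M')$ it has exactly
\[n!\prod_{s=1}^k\frac{2^{\nu_s}}{\nu_s!}\cdot\Big(\text{coefficient of }x_1^{a_1}\cdots x_m^{a_m}\text{ in }\frac{\exp(x_1+\dots+x_m)\,P_MP_{M'}}{\prod_{i<j}(x_i-x_j)}\Big)\]
orbits with stabilizer $F^\circ\cdot(H(M,M')\cap G)$ and with the unique class which restricts to $\alpha(M,M')$ on $H(M,M')\cap G$. It has no other orbits.

In type $D$ with $m=0$, the set $Y_e$ consists of $\frac12n!\prod_s2^{\nu_s}/\nu_s!$ copies of $[F,0]$.
\end{thm}

\begin{proof}
By Proposition \ref{flags}, $\cl{\cB_e}$ lies in $\mathsf B(D_G)$. By Proposition \ref{compare}, Lemma \ref{count} and 1.2(a), it is the restriction of $Y_e$ to $D_G$.

In type $C$ we have $D_G=D$. In type $B$, every $L(M,M')$ contains $(\sum g_j,0)$, and $D=D_G\oplus\bF_2\sum g_j$. So each pair restricts to one $D_G$-orbit, and different pairs give different orbits. In type $D$ with $m>0$, the element $g_1$ interchanges the two Springer fibres in $\cF(V)$. Since $H(M,M')\subset D_G$, each pair restricts to two copies of one orbit. The two factors $2$ cancel.

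Every $F$-orbit in $Y_e$ is a single $D_G$-orbit, and is determined by it, by Lemma \ref{restrict}. In type $D$ with $m=0$, the group $F$ is a product of symplectic groups, so only $|Y_e|$ is needed. The two Springer fibres in $\cF(V)$ are isomorphic, which gives the number stated. The assertion on $J_\bc$ is 1.3(b).
\end{proof}

\noindent{\bf Example.} Let $G=Sp_6$, with Jordan type $(2,2,2)$. By Proposition \ref{recursion}(d) only two pairs can occur. Their coefficients in $\Psi$ are $x_1/(x_1-x_3)$ and $x_3/(x_1-x_3)$. So $Y_e$ has $9$ fixed points with the zero class and $3$ fixed points with the spin class of $F=O_3$. This accounts for the twelve left cells in [QX] and for the nontrivial extension in [BDD].

\medskip
For $Spin(V)$ one pulls back $Y_e$ from $SO(V)$. The next result gives the remaining adjoint groups, and hence all isogeny types.

\begin{prop}\label{adjoint}
Let $G=Sp_{2n}$ or $SO_{2n}$, and let $\beta\in H^2(F/\{\pm1\})$ be the class of the extension $F$. Over $F/\{\pm1\}$, the set $Y_e$ is isomorphic to its twist by $\beta$. So an orbit $[H,\alpha]$ over $F$ has the two descents $[H/\{\pm1\},\bar\alpha]$ and $[H/\{\pm1\},\bar\alpha+\beta]$, which occur equally often if they are distinct.
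\end{prop}

\begin{proof}
Let $\omega\in W$ have length zero and be nontrivial on $-1$. Put $t_\omega=\sum_dt_{\omega d}$, summed over the distinguished involutions of $\bc$. Its inverse in $J_\bc$ is $\sum_d t_{d\omega^{-1}}$. Both rank matrices are nonnegative, so they are permutation matrices. Thus $t_\omega$ is a line bundle on the graph of a bijection of $Y_e$, and $-1$ acts on it by $-1$. This is the required isomorphism. The kernel of $H^2(H/\{\pm1\})\to H^2(H)$ is generated by $\beta$, which gives the last assertion.
\end{proof}

\section{Lusztig's conjecture}

By 1.3(b), $J_\bc$ is an algebra over the representation ring $R(F)$. We say that Lusztig's conjecture \emph{holds linearly} for $\bc$ if there are an ordinary finite $F$-set $Y'$ and an $R(F)$-linear isomorphism of based rings $J_\bc\simeq K_F(Y'\times Y')$. As in [L4], it must carry $t_w\mapsto t_{w^{-1}}$ to the transposed dual $x\mapsto x^*$.

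\begin{lem}\label{linear}
In types $B$, $C$, $D$, the conjecture holds linearly if and only if all classes $\alpha_y$ vanish.
\end{lem}

\begin{proof}
One direction is 1.3(b). For the other, let the orbit $[H,\alpha]$ correspond to the orbit $F/H'$ of $Y'$, with unit $t_d$. For $\rho\in R(F)$, the coefficient of $t_d$ in $\rho t_d$ is both $\dim\rho^H$ and $\dim\rho^{H'}$. Since $H$ is normal, $H=H'$. In particular $[F,0]$ corresponds to a fixed point.

The trivial line bundle on $F/H\times F/F$ is a basis element $x$ with $x^*x=\Ind_H^F1$. In $J_\bc$ it is an irreducible projective representation $\pi$ of class $\alpha$, and $x^*x=\Ind_H^F\End\pi$. Hence $\dim\pi=1$ and $\alpha=0$.
\end{proof}

An \emph{interval} is the set $I$ of all rows whose sizes lie between two given bounds. For $g,h\in D$ put
\[\alpha_I(g,h)=\sum_{j\in I}\ve_j(g)\ve_j(h)+\sum_{j\in I}\ve_j(g)\sum_{j\in I}\ve_j(h).\]
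Let $H_I=D_G$ if $|I|$ is odd, and let $H_I$ be the kernel of $\sum_{j\in I}\ve_j$ on $D_G$ if $|I|$ is even.

\begin{lem}\label{interval}
Let $G=Sp(V)$ or $SO(V)$. If $I$ is an interval with $|I|\ge3$, then $N(H_I,\alpha_I)>0$.
\end{lem}

\begin{proof}
By Lemma \ref{strip} we may assume that all parts are rows. Put $U_{\ge i}=\bigoplus_{i'\ge i}U_{i'}$. For $s$ of the parity that occurs, the weight space $V(s)$ of the $\mathfrak{sl}_2$-triple is identified with $U_{\ge|s|+1}$, and $e$ acts by inclusions and orthogonal projections. Let $I$ consist of the rows of size $i$ with $b\le i<c$, where $b$ is the size of a row and $c\equiv b\bmod2$. Let $Q$ be the quadric of isotropic lines in $U_{\ge b}\cap U_{\ge c}^\perp$.

For $\ell\in Q$ define a graded subspace $V_\ell$. It is $0$ in weights $s<1-b$, it is $\ell$ in weights $|s|\le b-1$, and it is $U_{\ge s+1}\cap U_{\ge c}^\perp$ in weights $s>b-1$. It is isotropic and $e$-stable. Conversely, every graded isotropic $e$-stable subspace with the same graded dimension is some $V_\ell$. This follows from the injectivity of $e$ in negative weights and the vanishing of the subspace in weight $c-1$.

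Consider the graded flags in $\cB_e$ which pass through some $V_\ell$, and whose weights decrease within $V_\ell$ and again after it. The condition of $e$-stability is automatic for them. They form an open and closed subvariety $Z$ of $\cB_e^{\C^*}$, which is a tower of flag bundles over $Q$. Pullback from $Q$ to $Z$ preserves Ext groups.

A spinor bundle on $Q$ is exceptional. It is $H_I$-equivariant with the twist $\alpha_I$, which is the commutator form of the spin group. So the Euler form on $Z$ is nonzero modulo $2$, and Proposition \ref{compare} applies.
\end{proof}

\begin{thm}\label{criterion}
{\rm(a)} For $G=Sp(V)$, Lusztig's conjecture holds linearly if and only if $m\le2$.

{\rm(b)} For $G=Spin(V)$, put $\bar m=2\lceil m/2\rceil$. The conjecture holds linearly if and only if $m\le4$, or some odd part has multiplicity at least $\bar m-2$, or the odd parts consist of three sizes each occurring twice.
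\end{thm}

\begin{proof}
(a) If $m\le2$, all forms $\alpha(M,M')$ vanish. If $m\ge3$, apply Lemma \ref{interval} to the set of all rows.

(b) Let $D_0=D\cap SO(V)$. The spin cover restricts to the form $w=\sum_j\ve_j\otimes\ve_j$ on $D_0$. By Lemma \ref{restrict}, the class of an orbit vanishes over $Spin(V)$ exactly when its form is $0$ or $w$.

On $D_0$ we have $\alpha_I+\alpha_{I^c}=w$. If $3\le|I|\le\bar m-3$, both summands are nonzero on $H_I$, so the conjecture fails. Such an interval exists outside the listed cases. Indeed, a multiplicity greater than $2$ provides one. If all multiplicities are at most $2$ and $\bar m\ge8$, some initial interval has size $3$ or $4$. If all are at most $2$ and $\bar m=6$, there is an interval of size $3$ unless the multiplicities are $2,2,2$.

Conversely, consider a pair occurring in $Y_e$, with $H=H(M,M')\cap D_0$ and form $\alpha$. If $u_j\in L(M,M')$, then $g_j+g_{j+1}$ lies in the radical of $\alpha$. If $u'_j\in L(M,M')$, it lies in the radical of $\alpha+w$. The cases $m\le2$ are trivial.

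In the first two cases there are $\bar m-2$ consecutive rows in which every two neighbours are joined in $M$ or $M'$. For $m=3,4$ this is automatic, and otherwise it is Proposition \ref{recursion}(d). These arcs alternate between $M$ and $M'$. So their vectors are all of the form $u_j$ or all of the form $u_j'$. Hence the even elements supported on these rows lie in the radical of a form $\alpha'\in\{\alpha,\alpha+w\}$. In type $D$ so does $\sum g_j$. These elements span a subgroup of index two in $D_0$, so $\alpha'=0$.

In the third case one matching is $\{1,2\},\{3,4\},\{5,6\}$. Then $g_1+g_2$, $g_3+g_4$, $g_5+g_6$ lie in the radical of some $\alpha'\in\{\alpha,\alpha+w\}$. If the other matching shares one of these arcs, then $H\ne D_0$. If not, it contains $\{2,3\}$, and $g_2+g_3$ lies in the same radical. In both cases the radical has index at most two in $H$, so $\alpha'=0$.
\end{proof}

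\section{$PSp_8(\C)$}

In [X, 8.3] it is conjectured that, for any connected reductive $G$ and any left cell $\Gamma$, the based ring $J_{\Gamma\cap\Gamma^{-1}}$ is $K_F(Y'\times Y')$ for an ordinary transitive $F$-set $Y'$.

\begin{thm}\label{xi}
This conjecture fails for $G=PSp_8$ and the Jordan type $(2,2,2,2)$.
\end{thm}

\begin{proof}
Over $Sp_8$ we have $F=O_4$. Among the pairs allowed by Proposition \ref{recursion}(d), the only one with a nonzero form is
\[M=\{1,4\},\{2,3\},\qquad M'=\{0,5\},\{1,2\},\{3,4\}.\]
Its orbit is $SO_4$ with the spin class. It occurs, by Lemma \ref{interval}.

Over $PSp_8$ we have $F=O_4/\{\pm1\}$, and the stabilizer is $F^\circ=SO_3\times SO_3$. The classes at the two points of the orbit are the spin classes of the two factors, which $F$ interchanges. Let $\Gamma$ be the corresponding left cell. The basis of $J_{\Gamma\cap\Gamma^{-1}}$ consists of the irreducible representations of $F^\circ$, together with its irreducible projective representations that are spinorial in both factors. Only the unit has rank one. So only one basis element satisfies $xx^*=1$.

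A transitive $F$-set has one or two points. In both cases $K_F(Y'\times Y')$ has two such basis elements.
\end{proof}

\chapter{The Cocenter of $J$ and the Exceptional Types}

Let $G$ be adjoint of exceptional type, and put $A=F/F^\circ$. By [C, Chapter 13], $A$ is cyclic except in the following cases.
\begin{itemize}
\item $A=S_3$ for $G_2(a_1)$; for $D_4(a_1)$ in $E_6$; for $D_4(a_1)$ and $E_7(a_5)$ in $E_7$; and for $D_4(a_1)$, $D_4(a_1)+A_1$, $E_7(a_5)$, $E_8(a_6)$, $E_8(b_5)$, $E_8(b_6)$ in $E_8$.
\item $F=S_4$ for $F_4(a_3)$, and $F=S_5$ for $E_8(a_7)$.
\end{itemize}
Here $(*)$ alone does not determine $Y_e$. In sections 5.1 and 5.2 we show that certain orbits cannot occur together. In section 5.3 we find orbits that do occur. Section 5.4 completes the determination.

\section{The cocenter}

This section applies to all types.

\begin{thm}\label{cocenter}
For a simply connected almost simple group, $J/[J,J]$ is torsion free.
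\end{thm}

\begin{proof}
For a conjugacy class $O$ of $W$, let $T_O$ be $\tilde T_w$ for some $w\in O$ of minimal length $l(O)$. By He and Nie [HN], the $T_O$ form a basis of $\cH/[\cH,\cH]$. Let $f_O:\cH\to\Z[q,q^{-1}]$ be the coordinate functions. They are traces.

Let $b$ be the element of the loop group attached to $O$, with Newton point $\nu$, and suppose $f_O(\tilde T_w)\ne0$. By [He, Theorem 6.1 and Corollary 10.4], the affine Deligne--Lusztig variety $X_w(b)$ satisfies
\[\tfrac12\big(l(w)+l(O)+\deg f_O(\tilde T_w)\big)-\langle\nu,2\rho\rangle\le\dim X_w(b)\le\tfrac12\big(l(w)+l(w_0)\big)-\langle\nu,\rho\rangle.\]
Since $l(O)\ge\langle\nu,2\rho\rangle$, we get $\deg f_O(\tilde T_w)\le l(w_0)$ for all $w$ and $O$. By 1.1(a), the $f_O$ therefore extend to continuous traces $\hat J\to\Z((q^{-1}))$. For each $x\in\hat J$, the values $f_O(x)$ tend to $0$ as $O$ varies.

Let $x\in J$ have a nonzero multiple in $[J,J]$. Then $f_O(x)=0$ for all $O$. Any trace $\theta:J\to\mathbb Q/\Z$ extends to a continuous trace $\hat J\to(\mathbb Q/\Z)((q^{-1}))$. The identity $\theta(y)=\sum_Of_O(y)\theta(T_O)$ holds on $\cH$, and hence on $\hat J$ by continuity. So $\theta(x)=0$ for every $\theta$, and $x\in[J,J]$.
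\end{proof}

\section{Orbits which cannot occur together}

Let $F^\circ\subset H_0\subset H_3\subset H_1\subset F$. Assume that $H_0$ is normal in $H_1$, with quotient $S_3$, and that $H_3/H_0$ has order three. Assume also that $H_1$ has a normal subgroup $C\supset F^\circ$, with $|C/F^\circ|=3$, which has no fixed point on $F/H_0$ and whose fixed points on $F/H_3$ are the two points of $H_1/H_3$.

\begin{prop}\label{exclude}
Let $\beta\in H^2(F)$. The set $Y_e$ does not contain two orbits $[H_0,\alpha_0]$ and $[H_3,\alpha_3]$ such that both $\alpha_0-\beta|_{H_0}$ and $\alpha_3-\beta|_{H_3}$ have order prime to $3$.
\end{prop}

\begin{proof}
Suppose that it does. Pull everything back to the simply connected group. Localize all groups $K_F(Y\times Y')$ at the maximal ideal $\mathfrak m\subset R(F)$ of elements of dimension divisible by $3$. By Theorem \ref{cocenter}, the cocenter of $(J_\bc)_{\mathfrak m}$ is torsion free.

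A class of order prime to $3$ has a projective representation of dimension prime to $3$. To see this, take any one, of dimension $3^rs$ with $3\nmid s$, and then a suitable tensor power of its $3^r$th exterior power. Let $\pi$ be such a representation of $H_i$, of class $\alpha_i-\beta$. The ring $R(H_i)_{\mathfrak m}$ is local, with residue map the dimension modulo $3$, by [Se, \S3]. So $\End\pi$ is a unit in it. Thus $\pi$ gives an isomorphism between $[H_i,\alpha_i]$ and $[H_i,\beta]$ in the category whose morphisms are the localized $K$-groups. Consequently $K_F(Y_1\times Y_1)_{\mathfrak m}$ is a corner of $(J_\bc)_{\mathfrak m}$, where $Y_1$ is the ordinary set $F/H_0\sqcup F/H_3$.

Let $\tau\in H_1$ map to a transposition. Let $s_0$ and $s_3$ be the trivial line bundles on the graphs of right multiplication by $\tau$ on the two orbits. Let $p$ be the trivial line bundle on the graph of $F/H_0\to F/H_3$. Then $pp^*=1+\omega+\omega^2$, where $\omega$ is a nontrivial character of $H_3/H_0$. Since $s_3$ inverts $\omega$, each $s_3\omega^i$ is conjugate to $s_3$. On the other hand $p^*s_3p$ is the sum of the right multiplications by the three transpositions, and each is conjugate to $s_0$. Modulo commutators we obtain
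\[3s_3\equiv s_3pp^*\equiv p^*s_3p\equiv3s_0.\]
So $s_3-s_0$ vanishes in the cocenter.

Now restrict the rank matrix of a bundle to the $C$-fixed points and reduce it modulo $3$. This operation is multiplicative, since the other $C$-orbits have three elements. The resulting matrices commute with $\tau$. Hence
\[\theta(x)=\sum_{y\in Y^C}\operatorname{rank}x_{y,\tau y}\bmod3\]
is a trace on the whole localized category. But $\theta(s_3)=2$ and $\theta(s_0)=0$, a contradiction.
\end{proof}

\section{Left cells of the finite Weyl group}

Let $\sigma(e,\rho)$ be the Springer representation attached to an irreducible representation $\rho$ of $A$. If $e$ is special, then $\bc\cap W_0$ is the two-sided cell of $W_0$ containing $\sigma(e,1)$, and $a(\bc)=\dim\cB_e$ [L4, 4.8].

\begin{lem}\label{finite}
Let $e$ be special, and let $d$ be the distinguished involution of a left cell $\Gamma_0$ of $W_0$ contained in $\bc$. The multiplicity of $\rho$ in $\C[O_d]$ equals that of $\sigma(e,\rho)$ in the representation of $\Gamma_0$.
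\end{lem}

\begin{proof}
The first number is the trace of $t_d$ on $E=\Hom_A(\rho,\C[Y_e])$. By 1.1(b), it is the coefficient of $q^{a(\bc)}$ in $\tr(C_d,\phi^*E)$. By 1.3(c), the restriction of $\phi^*E$ to the finite Hecke algebra consists of $\sigma(e,\rho)$ and of Springer representations of larger orbits $e'$. The latter have $a$-value at most $\dim\cB_{e'}<a(\bc)$ [GM, \S2], so $C_d$ kills them. The representation $\sigma(e,\rho)$ contributes the trace of $t_d$ on it, which is its multiplicity in $\Gamma_0$.
\end{proof}

We use the following facts from [L1, Chapters 4 and 13] and [L3].

\fact{a} All the listed orbits in types $E$ are special, except $E_7(a_5)$ in $E_8$.

\fact{b} For the special ones with $A=S_3$ in types $E$, other than $E_8(b_6)$, some left cell contains $\sigma(e,\rho)$ twice, where $\rho$ is two-dimensional.

\fact{c} For $E_8(a_7)$, some left cell contains $\sigma(e,\rho)$ three times, where $\rho$ is the reflection representation of $S_5$.

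\fact{d} For $E_8(b_6)$, the Springer representations for the trivial, two-dimensional and sign representations are $\phi_{2240,10}$, $\phi_{175,12}$, $\phi_{840,13}$. Some left cell carries $\phi_{2240,10}+\phi_{840,13}$.

\begin{lem}\label{exists}
If $A=S_3$ and $G$ has type $E$, then $Y_e$ has a free $A$-orbit, except for $E_8(b_6)$, where it has an orbit with stabilizer of order three. For $E_8(a_7)$ it has an orbit whose stabilizer is generated by a transposition.
\end{lem}

\begin{proof}
For special $e$ this follows from Lemma \ref{finite} and (b)--(d), since the stated multiplicities determine the stabilizer.

Let $e$ be $E_7(a_5)$ in $E_8$. A maximal torus $T$ of $F$ has rank one. Its centralizer in $G$ is a Levi subgroup of type $E_7$, and $Z_F(T)/T=A$. The variety $\cB_e^T$ is a union of copies of the Springer fibre for $E_7$. Let $Y'$ be the set $Y_e$ for $E_7$. By 1.3(a) and localization in $T$-equivariant $K$-theory, the $A$-module $\bF_3(t)[Y_e]$ is a nonzero sum of copies of $\bF_3(t)[Y']$. The element $\sum_{a\in A}\operatorname{sgn}(a)a$ acts nontrivially on a permutation module in characteristic $3$ exactly when there is a free orbit. So the free orbit in $Y'$ gives one in $Y_e$.
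\end{proof}

\section{The twelve remaining cells}

When $A=S_3$, let $F_2$ and $F_3$ be the preimages in $F$ of subgroups of order two and three. Subgroups $S_i$ and $S_i\times S_j$ of a symmetric group are the standard ones, and $\mathrm{Dih}_8$ is dihedral of order eight.

\begin{thm}\label{exceptional}
Let $G$ be adjoint of exceptional type, with $A$ not cyclic. Then $Y_e$ is the unique centrally extended $F$-set which satisfies $(*)$ and the following condition.

{\rm(a)} If $A=S_3$ and $e$ is not $E_8(b_6)$, there is no orbit $[F_3,\alpha]$ with $\alpha$ invariant under $F$.

{\rm(b)} If $e$ is $E_8(b_6)$, there is no free orbit.

{\rm(c)} If $F=S_4$ or $S_5$, all classes vanish, and every stabilizer is conjugate to one of
\[S_2,\quad S_2\times S_2,\quad S_3,\quad \mathrm{Dih}_8,\quad S_4,\quad S_3\times S_2,\quad S_5.\]
\end{thm}

\begin{proof}
For $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$, the sign character of $A$ does not occur in $H_*(\cB_e)$ [C, Chapter 13]. In these cases every stabilizer therefore contains an odd permutation.

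(a) For $G_2$ the condition follows from this remark. In types $E$, the group $F^\circ$ is semisimple of type $\emptyset$, $A_1$, $A_1^3$ or $D_4$, except in $E_6$. There it is a torus of rank two on which $A$ acts faithfully. So $H^2(F^\circ)$ has no $3$-torsion, and $\Hom(F_3,\C^*)=\Z/3$.

If $\alpha\in H^2(F_3)$ is invariant, its $3$-primary part extends to a class $\beta$ on $F$, by transfer. There is a free orbit by Lemma \ref{exists}. Proposition \ref{exclude}, with $H_0=F^\circ$ and $H_3=C=F_3$, then excludes $[F_3,\alpha]$.

For uniqueness, Theorem \ref{cyclic} gives $N(H,\alpha)$ for $H=F^\circ,F_2,F_3$. Restriction $H^2(F)\to H^2(F_3)$ is injective, because $H^2(\Z/2,\C^*)$ and $H^1(\Z/2,\Hom(F_3,\C^*))$ vanish. Under condition (a) we thus have $N(F,\beta)=N(F_3,\beta|_{F_3})$. Now apply 1.2(a).

(b) Here $F=S_3$, so all classes vanish. Lemma \ref{exists} and Proposition \ref{exclude} exclude free orbits. The other three orbits have linearly independent permutation characters, which gives uniqueness.

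(c) Let $g=(12)(34)$, so that $Z_F(g)=\mathrm{Dih}_8$. Let $\kappa$ be the character of this group whose kernel is cyclic of order four. We claim that $\kappa$ does not occur in $H_*(\cB_e^g)$.

By [So], $Z_G(g)$ is $Spin_9$ or a half-spin group of type $D_8$, and $e$ has Jordan type $(5,3,1)$ or $(7,5,3,1)$ in it. The character $\ve_1+\ve_3$ is nontrivial on every $H(M,M')\cap SO(V)$ for $m=3,4$. By Theorem \ref{classical} it does not occur in the homology of the Springer fibre for $Z_G(g)$. Its kernel contains $g_1+g_3$, which acts by $-1$ on a space of dimension $6$ or $10$, and so lifts to an element of order four. Hence this character is $\kappa$, and the claim follows.

By $(*)$, the character of $Z_F(g)$ on $H_*(\cB_e^g)$ is the sum, over the orbits of $Z_F(g)$ on $Y_e^g$, of the characters induced from $\alpha_y(g,\cdot)$. Therefore
\[\alpha_y(g,\cdot)\ne\kappa\quad\text{on }F_y\cap Z_F(g),\qquad\text{for all }y\in Y_e^g.\]

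Up to conjugacy, the subgroups of $S_5$ containing an odd permutation are the seven listed, the cyclic groups of orders $4$ and $6$, and the Frobenius group of order $20$. The inequality excludes the cyclic group of order $4$ and the Frobenius group.

Among the remaining groups, only those containing $S_2\times S_2$ have nonzero classes. Such a class restricts nontrivially to $S_2\times S_2$. Then $\alpha_y(g,\cdot)$ is $-1$ on $(12)$, and is trivial on $g$ and on its square roots. So it agrees with $\kappa$, which is excluded. Thus all classes vanish.

The cyclic group of order $6$ is excluded by Lemma \ref{exists} and Proposition \ref{exclude}. Here we take $H_0=\langle(45)\rangle$, $H_1=S_3\times S_2$ and $C=\langle(123)\rangle$.

Finally, since all classes vanish, $(*)$ gives the number of fixed points of every abelian subgroup with two generators. A $5$-cycle gives the multiplicity of the stabilizer $S_5$. A $4$-cycle and the group of double transpositions in $S_4$ then give those of $S_4$ and $\mathrm{Dih}_8$: these two orbits have $1,1$ fixed points for the first subgroup and $1,3$ for the second. An element of order $6$, a $3$-cycle, the group $S_2\times S_2$ and a transposition give, in turn, the multiplicities of $S_3\times S_2$, $S_3$, $S_2\times S_2$ and $S_2$. For $F=S_4$ one omits the elements of orders $5$ and $6$.
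\end{proof}

For $E_8(b_6)$, [L5, 2.5 and 2.8] predicts trivial stabilizers in place of stabilizers of order three. Lemma \ref{exists} and part (b) show that the opposite holds.

Theorems \ref{cyclic}, \ref{classical} and \ref{exceptional}, together with Proposition \ref{adjoint}, determine $Y_e$ for all adjoint groups. By 1.3(b) they determine the based ring $J_\bc$ for every almost simple group and every two-sided cell.

\backmatter
\begin{thebibliography}{BGLL}

\bibitem[BGLL]{BGLL} D. Bergh, S. Gorchinskiy, M. Larsen, V. Lunts, \emph{Categorical measures for finite group actions}, J. Algebraic Geom. 30 (2021).

\bibitem[B]{B} R. Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).

\bibitem[BDD]{BDD} R. Bezrukavnikov, S. Dawydiak, G. Dobrovolska, \emph{On the structure of the affine asymptotic Hecke algebras}, arXiv:2110.15903.

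\bibitem[BKK]{BKK} R. Bezrukavnikov, I. Karpov, V. Krylov, \emph{A geometric realization of the asymptotic affine Hecke algebra}, arXiv:2312.10582.

\bibitem[BL]{BL} R. Bezrukavnikov, I. Losev, \emph{Dimensions of modular irreducible representations of semisimple Lie algebras}, arXiv:2005.10030.

\bibitem[BM]{BM} R. Bezrukavnikov, I. Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).

\bibitem[BO]{BO} R. Bezrukavnikov, V. Ostrik, \emph{On tensor categories attached to cells in affine Weyl groups II}, Adv. Stud. Pure Math. 40 (2004).

\bibitem[Bi]{Bi} F. Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. 140 (2004).

\bibitem[BLL]{BLL} A. Bondal, M. Larsen, V. Lunts, \emph{Grothendieck ring of pretriangulated categories}, Int. Math. Res. Not. (2004).

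\bibitem[C]{C} R. Carter, \emph{Finite groups of Lie type}, Wiley, 1985.

\bibitem[CP]{CP} J. Collins, A. Polishchuk, \emph{Gluing stability conditions}, Adv. Theor. Math. Phys. 14 (2010).

\bibitem[DLP]{DLP} C. De Concini, G. Lusztig, C. Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. 1 (1988).

\bibitem[DZ]{DZ} P. Di Francesco, P. Zinn-Justin, \emph{Quantum Knizhnik--Zamolodchikov equation, generalized Razumov--Stroganov sum rules and extended Joseph polynomials}, J. Phys. A 38 (2005).

\bibitem[E]{E} A. Elagin, \emph{Descent theory for semiorthogonal decompositions}, Sb. Math. 203 (2012).

\bibitem[GM]{GM} M. Geck, G. Malle, \emph{On special pieces in the unipotent variety}, Experiment. Math. 8 (1999).

\bibitem[GR]{GR} M. Geck, R. Rouquier, \emph{Centers and simple modules for Iwahori--Hecke algebras}, Progr. Math. 141 (1997).

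\bibitem[GRR]{GRR} P. Gunnells, A. Rose, D. Rumynin, \emph{Generalised Burnside rings, $G$-categories and module categories}, arXiv:1110.4722.

\bibitem[He]{He} X. He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. 179 (2014).

\bibitem[HN]{HN} X. He, S. Nie, \emph{Minimal length elements of extended affine Weyl groups}, Compos. Math. 150 (2014).

\bibitem[Ho]{Ho} D. K. Hoang, \emph{Geometry of the fixed points loci and discretization of Springer fibers in classical types}, arXiv:2405.10105.

\bibitem[K]{K} D. Kim, \emph{Euler characteristic of Springer fibers}, Transform. Groups 24 (2019).

\bibitem[L1]{L1} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Studies 107, 1984.

\bibitem[L2]{L2} G. Lusztig, \emph{Cells in affine Weyl groups II}, J. Algebra 109 (1987).

\bibitem[L3]{L3} G. Lusztig, \emph{Leading coefficients of character values of Hecke algebras}, Proc. Sympos. Pure Math. 47(2) (1987).

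\bibitem[L4]{L4} G. Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).

\bibitem[L5]{L5} G. Lusztig, \emph{Discretization of Springer fibres}, arXiv:1712.07530.

\bibitem[O]{O} D. Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. 41 (1993).

\bibitem[P]{P} J. Parkinson, \emph{Lusztig's asymptotic algebra and a cell factorisation for the second lowest two-sided cell in type $\tilde B_n$}, arXiv:2610.25771.

\bibitem[QX]{QX} Y. Qiu, N. Xi, \emph{The based rings of two-sided cells in an affine Weyl group of type $\tilde B_3$, I, II}, arXiv:2107.08983, arXiv:2202.00302.

\bibitem[Se]{Se} G. Segal, \emph{The representation ring of a compact Lie group}, Publ. Math. IH\'ES 34 (1968).

\bibitem[So]{So} E. Sommers, \emph{A generalization of the Bala--Carter theorem for nilpotent orbits}, Int. Math. Res. Not. (1998).

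\bibitem[TV]{TV} G. Tabuada, M. Van den Bergh, \emph{Noncommutative motives of separable algebras}, Adv. Math. 303 (2016).

\bibitem[X]{X} N. Xi, \emph{The based ring of two-sided cells of affine Weyl groups of type $\tilde A_{n-1}$}, Mem. Amer. Math. Soc. 157 (2002), no. 749.

\end{thebibliography}
\end{document}
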